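\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\psl}{\widetilde{PSL_{2}(\mathbb{R})}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}

\title{Unstable Constant Mean Curvature Spheres and Non-unique Isoperimetric Domains in $\psl$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study constant mean curvature spheres for the left invariant metrics on $\psl$ which are close to, but different from, those with a four dimensional isometry group. We prove that the volume enclosed by these spheres oscillates as the mean curvature decreases to its critical value. It follows that infinitely many of the spheres are unstable, that they do not foliate the complement of a point, and that isoperimetric domains are not determined by their volume. This disproves conjectures of Meeks, Mira, P\'erez and Ros.
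\end{abstract}

\section{Introduction}
Much of the classical theory of minimal and constant mean curvature (cmc) surfaces has been extended to homogeneous 3-manifolds. The spaces $\mathbb{E}(\kappa,\tau)$, whose isometry groups have dimension four, were treated first. Abresch and Rosenberg \cite{AR} proved that their cmc spheres are rotational, and Younes \cite{Y} developed the Jenkins--Serrin theory of minimal graphs in one of them, $\psl$ with its standard metric. Meeks, Mira, P\'erez and Ros \cite{MMPR2} then classified the cmc spheres of every homogeneous 3-manifold $X$. If $X$ is diffeomorphic to $\R^3$, there is exactly one sphere $S_H$, up to congruence, for each mean curvature $H$ larger than a critical value $H_X$.

These spheres were expected to play in $X$ the role of the round spheres of $\R^3$. The following statements are parts of the Isoperimetric Domains Conjecture and of the CMC Product Foliation Conjecture of Meeks, Mira, P\'erez and Ros; see the lists of open problems in \cite{MP} and \cite{MPT}.
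\begin{enumerate}
\item[(A)] Every sphere $S_H$ bounds an isoperimetric domain.
\item[(B)] For each volume, the isoperimetric domain is unique up to congruence.
\item[(C)] The complement of a point has a smooth product foliation by cmc spheres.
\end{enumerate}
Statements (A) and (B) hold in $\R^3$, in $\mathbb{H}^3$ and in $\mathbb{H}^2\times\R$ (see \cite{HH}). Espinar and Mira \cite{EM} have recently proved them in the Heisenberg group. In this paper we show that all three statements fail in $\psl$, for left invariant metrics arbitrarily close to the standard one.

More precisely, up to homothety the left invariant metrics on $\psl$ are
\[
g_{c,t}=e^{-2t}\omega_1^2+e^{2t}\omega_2^2+c^2\omega_3^2,\qquad c>0,\quad t\in\R,
\]
where the $\omega_i$ are the canonical forms of the unit tangent bundle of $\mathbb{H}^2$ (see section 2). The metric $g_{c,0}$ is that of $\mathbb{E}(-1,c/2)$, and $g_{1,0}$ is the metric studied in \cite{Y}. We call a closed cmc surface \emph{stable} if the second variation of area is non-negative for all volume preserving variations.

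We prove the following.
\begin{thm}\label{main}
For every $c>0$ there is $t_0>0$ such that, if $0<|t|<t_0$, the space $X=(\psl,g_{c,t})$ has the following properties.
\begin{enumerate}
\item[(i)] There are embedded unstable cmc spheres enclosing arbitrarily large volumes. In particular, these spheres do not bound isoperimetric domains.
\item[(ii)] For some $\delta>0$, every sufficiently large volume $v$ is enclosed by at least $\delta v^{1/3}$ pairwise non-congruent, embedded, stable cmc spheres.
\item[(iii)] The complement of a point has no smooth product foliation by cmc spheres.
\item[(iv)] There are two non-congruent isoperimetric domains with the same volume.
\end{enumerate}
\end{thm}
The number $t_0$ can be chosen locally uniformly in $c$, so the counterexamples contain an open set of left invariant metrics. Theorem \ref{main} comes from an asymptotic formula for the volume $V(H)$ enclosed by $S_H$.
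\begin{thm}\label{asym}
Let $c>0$ and $B=1+c^2$. There are constants $t_1>0$, $C$, $b$ and $\varphi_0$, depending only on $c$, and a positive function $\lambda(t)$, with the following property. Let $X=(\psl,g_{c,t})$ with $|t|<t_1$, and let
\[
H=H_X+\frac{\lambda(t)}{2}\Big(\sqrt{1+B\eps^2}-1\Big),\qquad 0<\eps\le1 .
\]
Then $S_H$ is embedded and
\begin{equation}\label{formula}
V(H)=\frac{4\pi^2}{B\eps^3}\left(1+bt^2+\frac{3c^3t^2}{64B}\sin\Big(\frac{4\pi}{c\,\eps}+\varphi_0\Big)+\mathcal{R}\right),
\qquad |\mathcal{R}|\le C\big(|t|^3+\eps\big).
\end{equation}
\end{thm}
The following picture explains the oscillation, although the proof does not depend on it. A large sphere consists of two caps joined by a long band. When $t\neq0$, the metric has a preferred horizontal direction, which turns as one moves along the fibers. Each cap is deformed according to the preferred direction at its own height. The band is conformally thin, so the interaction between the two deformations does not die out as the caps separate, and it depends periodically on their distance.

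For $t=0$ the stability of the spheres was studied by Torralbo and Urbano \cite{TU}. We use their observation that the Jacobi operator of a rotational sphere is conformal to that of a round sphere. For fixed $H$, a small change of $t$ does not affect stability. The main difficulty is therefore to perturb all the large spheres at once. We do this by a two scale construction in the manner of periodic homogenization \cite{BLP}. Its leading term corresponds to the invariant surfaces of critical mean curvature found in \cite{MMPR1}.

The paper is organized as follows. In section 2 we describe the left invariant metrics of $\psl$ in coordinates. In section 3 we recall the classification of cmc spheres and parametrize the rotational ones.

In section 4 we construct approximate solutions for $t\ne0$. In section 5 we correct them to exact solutions, which depend holomorphically on $t$ in a disc independent of $\eps$. This controls the remainder in the Taylor expansion of the volume.

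In section 6 we compute the second order term of this expansion, and in section 7 we prove the two theorems.

\section{The space $\psl$}
\subsection{A model for $\psl$}
As in \cite{Y}, we identify $PSL_2(\R)$ with the unit tangent bundle of the Poincar\'e disc. We write a point of the disc as $Te^{i\theta}$, where $T=\tanh(r/2)$ and $r$ is the hyperbolic distance to the origin. We let $z$ be the angle from the real axis to a unit tangent vector; on the universal cover $z$ ranges over $\R$. Set $\psi=z-\theta$. A basis of left invariant forms is given by
\[
\omega_1+i\omega_2=e^{-i\psi}(dr+i\sinh r\,d\theta),\qquad
\omega_3=dz+(\cosh r-1)\,d\theta=d\psi+\cosh r\,d\theta .
\]

\subsection{Metrics on $\psl$}
By Milnor's description of unimodular groups \cite{Mi}, every left invariant metric on $\psl$ is homothetic to some $g_{c,t}$. From now on $c$ is fixed and $B=1+c^2$. Constants may depend on $c$, and all our estimates are locally uniform in $c$.

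The left invariant fields
\[
E_1+iE_2=e^{-i\psi}(\partial_r+ie_\theta),\qquad E_3=\frac1c\,\partial_z,\qquad\text{where } e_\theta=\frac{1}{\sinh r}\,\partial_\theta-T\partial_z,
\]
are orthonormal for $g_{c,0}$. They are divergence free, since the group is unimodular. The volume form of $g_{c,t}$ does not depend on $t$. The algebraic volume enclosed by a closed oriented surface $\Sigma$ is
\[
\Vol(\Sigma)=c\int_\Sigma(\cosh r-1)\,d\theta\wedge dz .
\]
If $N=\sum N_iE_i$ and $dA$ are the unit normal and the area element of $\Sigma$ for $g_{c,0}$, then its area for $g_{c,t}$ is
\begin{equation}\label{area}
\Area_t(\Sigma)=\int_\Sigma\big(e^{2t}N_1^2+e^{-2t}N_2^2+N_3^2\big)^{1/2}\,dA .
\end{equation}
The surfaces of constant mean curvature $k/2$ are the critical points of $\Area_t-k\Vol$.

\subsection{Isometries}
The maps $(r,\theta,z)\mapsto(r,-\theta,-z)$ and $(r,\theta,z)\mapsto(r,\theta+\pi,z)$ change the signs of two of the forms $\omega_i$. They generate a group $\Gamma$ of order four, which acts by isometries of every $g_{c,t}$.

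\section{Constant mean curvature spheres in $\psl$}
We will use the following result of Meeks, Mira, P\'erez and Ros.
\begin{thm}[\cite{MMPR2}]\label{mmpr}
Let $X$ be $\psl$ with a left invariant metric. There is a number $H_X>0$ such that $X$ contains an immersed sphere $S_H$ of constant mean curvature $H\ge0$ if and only if $H>H_X$. This sphere is unique up to isometries of $X$, it is Alexandrov embedded, and its Jacobi operator has index one. The spheres can be chosen to depend analytically on $H$, and they are small and nearly round when $H$ is large.
\end{thm}
In particular $V(H)=\Vol(S_H)$ is analytic on $(H_X,\infty)$, and it is bounded on $[H_1,\infty)$ for every $H_1>H_X$. The next criterion is well known, see \cite{Ko}.
\begin{lem}\label{koiso}
The sphere $S_H$ is stable if $V'(H)<0$ and unstable if $V'(H)>0$.
\end{lem}
\begin{proof}
Let $L$ be the Jacobi operator, $\mathcal{Q}(u,w)=-\int uLw$, and $f$ the outward normal speed of the family $S_H$. Then $Lf=-2$, so that $\mathcal{Q}(u,f)=2\int u$ and $\mathcal{Q}(f,f)=2V'(H)$. If $V'(H)\ne0$, the space of functions is therefore the $\mathcal{Q}$-orthogonal direct sum of $\R f$ and the functions of mean zero. Since $\mathcal{Q}$ has index one, exactly one of the two summands contains a negative direction.
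\end{proof}

\subsection{The rotational spheres}
For $t=0$ the spheres are rotational and explicit, see \cite{AR} and \cite{To}. We need them in conformal coordinates. Let $\Sp$ be the unit round sphere, with height $\nu\in[-1,1]$, longitude $\chi$ and area element $d\mu=d\nu\,d\chi$. On $\Sp$, the symbols $\nabla$, $\dv$ and $\Delta$ refer to the round metric. For $0<\eps\le1$ we set
\begin{gather*}
h=\sqrt{1+B\eps^2},\qquad \beta=\frac{4h}{c},\qquad \rho=\sqrt{\nu^2+\eps^2},\\
F=h^2+c^2\nu^2=1+\eps^2+c^2\rho^2,\qquad
\alpha=\arctan\frac{c\nu}{h},\qquad \Theta=\frac{\beta}{2\eps}\arctan\frac{\nu}{\eps}.
\end{gather*}
Note that $2\Theta'=\beta/\rho^2$ and $h^2+c^2=B(1+\eps^2)$.
\begin{prop}\label{rot}
The formulae
\[
Te^{i\theta}=\frac{\sqrt{1-\nu^2}\,e^{i\chi}}{h+ic\nu},\qquad z=z_0(\nu):=\Theta-2\alpha
\]
define an embedding of $\Sp$ with constant mean curvature $h/2$ for $g_{c,0}$. Its outward normal $N$ satisfies
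\begin{equation}\label{normal}
N=hT\partial_r-c\nu Te_\theta+\nu E_3,\qquad q:=N_1+iN_2=\sqrt{1-\nu^2}\,e^{i(\chi-\Theta)}.
\end{equation}
The embedding is conformal, and its area element and Jacobi operator are given by
\begin{equation}\label{jacobi}
dA=\frac{4(1+\eps^2)}{B\rho^4}\,d\mu,\qquad Lu\,dA=(\Delta u+2u)\,d\mu .
\end{equation}
\end{prop}
\begin{proof}
We have $\theta=\chi-\alpha$, $T^2=(1-\nu^2)/F$ and $1-T^2=B\rho^2/F$. Writing $r=r_0(\nu)$, we obtain
\begin{equation}\label{profile}
\cosh r_0-1=\frac{2(1-\nu^2)}{B\rho^2},\qquad
r_0'=-\frac{2(1+\eps^2)\nu}{TF\rho^2},\qquad
z_0'=\frac{2h(1+\eps^2)}{cF\rho^2}>0 .
\end{equation}
The field $N$ in \eqref{normal} has unit length. Its dual form is $hT\,dr+c\nu\,dz$, which vanishes on the surface by \eqref{profile}. Moreover $q=e^{-i\psi}T(h-ic\nu)$, which is the stated expression. Where $\nu\ne0$ we extend $N$ by vertical translations, and its divergence is $\partial_r(hT\sinh r)/\sinh r=h$.

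In the coordinates $(\nu,\theta)$, the induced metric satisfies
\[
|\partial_\theta|^2=\frac{4(1+\eps^2)(1-\nu^2)}{B\rho^4},\qquad
\langle\partial_\nu,\partial_\theta\rangle=\alpha'|\partial_\theta|^2,\qquad
dA=\frac{c\,z_0'\sinh r_0}{hT}\,d\nu\,d\theta .
\]
It is thus $4(1+\eps^2)/(B\rho^4)$ times the round metric. Finally $L\nu=0$, because $E_3$ is a Killing field. Since $\Delta\nu=-2\nu$, this determines the potential of $L$.
\end{proof}
By \eqref{profile}, the enclosed volume is
\begin{equation}\label{V0}
V_0=\frac{8\pi h(1+\eps^2)}{B}\int_{-1}^1\frac{1-\nu^2}{F\rho^4}\,d\nu=\frac{4\pi^2}{B\eps^3}\big(1+O(\eps)\big).
\end{equation}
\begin{rem}\label{kernel}
The group $\Gamma$ acts on $\Sp$ by the half turns about the three coordinate axes. No non-zero linear function is invariant under this action. Hence $\Delta+2$ is invertible on $\Gamma$-invariant functions.
\end{rem}

\section{Approximate Solutions}
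\subsection{Graphs over a rotational sphere}
Fix a smooth even function $\xi(\nu)$ with values in $[0,1]$, equal to $1$ for $|\nu|\le\frac12$ and to $0$ for $|\nu|\ge\frac34$. Put $\zeta=(1-\xi)\operatorname{sign}\nu$. For a function $u$ on $\Sp$, let $\Sigma[u]$ be the surface
\[
(r,\theta,z)=(r_0+\xi u,\ \chi-\alpha,\ z_0+\zeta u).
\]
The normal component of $\xi\partial_r+\zeta\partial_z$ along $\Sigma[0]$ is $j=hT\xi+c\nu\zeta$. It is smooth and positive for $(x,\eps)\in\Sp\times[0,1]$. Up to vertical translations, the caps $\{\pm\nu\ge\frac18\}$ of $\Sigma[0]$ depend smoothly on $\eps\in[0,1]$. Over the band $|\nu|\le\frac12$, the surface $\Sigma[u]$ is a radial graph. As $z_0'$ is bounded below, $\Sigma[u]$ is an embedded sphere whenever $u$ is real and $\sup|u|$ is less than a constant independent of $\eps$.

We will consider functions and tensor fields on $\Sp$ which depend on $\eps$ and on some complex parameters. We call such an object \emph{regular} if it has the form $f(x,\Theta(\nu),\eps)$, where $f$ is smooth on $\Sp\times(\R/\pi\mathbb{Z})\times[0,1]$ and holomorphic in the parameters in a fixed neighborhood of zero. Since $\rho^2\Theta'=\beta/2$, the operator $\rho^2\nabla$ preserves regularity.
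\begin{lem}\label{lagr}
Both $\Area_t(\Sigma[u])$ and $\Vol(\Sigma[u])$ have the form
\[
\int_\Sp\rho^{-4}\mathcal{F}(u,\rho^2\nabla u,t)\,d\mu,
\]
where $\mathcal{F}$ is regular, its three displayed arguments being the parameters.
\end{lem}
\begin{proof}
On the caps this is clear, because $\rho$ is bounded below there and the metric is analytic and $\pi$-periodic in $z$. On the band, $\Sigma[u]$ is a graph $r=R(\theta,\psi)$ with $R=r_0+u$. A conormal to it is $dr+(R_\psi\cosh R-R_\theta)\,d\theta-R_\psi\,\omega_3$. Put
\[
y=e^{-2R},\qquad P=R_\psi,\qquad Q=e^{-R}R_\theta,
\]
and
\[
\Phi_\psi(p_1,p_2,p_3)^2=e^{2t}(p_1\cos\psi+p_2\sin\psi)^2+e^{-2t}(p_2\cos\psi-p_1\sin\psi)^2+p_3^2 .
\]
Then the density of $\Area_t-k\Vol$ with respect to $d\theta\,d\psi=z_0'\,d\mu$ is $\frac c2e^R\Lambda+ck$, where
\begin{equation}\label{Lambda}
\Lambda=\Phi_\psi\big(1-y,\ (1+y)P-2Q,\ (1-y)P/c\big)-k(1+y).
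\end{equation}
By \eqref{profile}, on the band the functions $\rho^2e^{r_0}$ and $\rho^2z_0'$ are smooth and positive up to $\eps=0$. The function
\[
p:=\frac{dr_0}{dz}=-\frac{c\nu}{hT}
\]
is smooth as well, and $\psi=\Theta-\alpha-\chi$. In the coordinates $(\theta,z)$ we have $P=p+u_z$ and $Q=e^{-R}(P+u_\theta)$. So $y$, $P$ and $Q$ are regular functions of $(u,\rho^2\nabla u)$. The radicand in \eqref{Lambda} is bounded away from zero when the parameters vanish, and the lemma follows.
\end{proof}
On the band, the Euler--Lagrange expression of $\Area_t-k\Vol$ with respect to $d\mu$ is $\frac c2z_0'e^R\,\mathcal{H}$, where
\begin{equation}\label{EL}
\mathcal{H}=\Lambda-2y\Lambda_y-P\Lambda_P-Q\Lambda_Q-\frac{d}{d\psi}\Lambda_P-e^{-R}\frac{d}{d\theta}\Lambda_Q .
\end{equation}
Here $d/d\psi$ and $d/d\theta$ are total derivatives in the coordinates $(\theta,\psi)$.

\subsection{A periodic solution}
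Let $\phi(\psi,P)=\Phi_\psi(1,P,P/c)$, and note that $\phi(-\psi,-P)=\phi(\psi,P)$. If we neglect $y$ and the dependence on $\theta$, the equation $\mathcal{H}=0$ becomes
\begin{equation}\label{cell}
\phi-P\phi_P-\frac{d}{d\psi}\phi_P=k,\qquad P=R'(\psi).
\end{equation}
We look for a constant $k=k_0$ and an even, $\pi$-periodic solution $R=w_0(\psi)$ of mean zero. For $t=0$ we have the solution $w_0=0$, $k_0=1$. The linearization there is $(\dot w,\dot k)\mapsto-Bc^{-2}\dot w''-\dot k$, which is an isomorphism onto the even $\pi$-periodic continuous functions. The implicit function theorem gives a solution $(w_0,k_0)$ which is holomorphic in $t$ near $0$ and smooth in $\psi$.

Denote the mean over $\psi$ by $\langle\cdot\rangle$, and set
\[
a(\psi)=e^{w_0}\phi_{PP}(\psi,w_0'),\qquad \bar a=\langle1/a\rangle^{-1},\qquad \lambda(t)=\frac{c^2\,\bar a}{B\langle e^{w_0}\rangle}.
\]
Let $w_1$ be the odd $\pi$-periodic function with $a(1+w_1')=\bar a$. For $t=0$ we have $w_1=0$ and $\lambda=1$. Changing $t$ into $-t$ amounts to shifting $\psi$ by $\pi/2$, so $k_0$ and $\lambda$ are even in $t$.

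Our approximate solution, and twice the mean curvature that we prescribe, are
\begin{equation}\label{ansatz}
u^*=\xi(2\nu)\big(w_0(\psi)+p\,w_1(\psi)\big),\qquad k=k_0(t)+\lambda(t)(h-1).
\end{equation}
The function $u^*$ is regular and $\Gamma$-invariant. For $t=0$ we have $u^*=0$ and $k=h$.

\subsection{The error}
Let $\cN(v)$ be the Euler--Lagrange expression, with respect to $d\mu$, of the functional
\[
v\longmapsto(\Area_t-k\Vol)(\Sigma[u^*+v]),
\]
with $k$ as in \eqref{ansatz}. Lemma \ref{lagr} alone only bounds $\cN(0)$ by $C\rho^{-4}$. The choices above give much more, and they do so for every constant $v$.
\begin{lem}\label{error}
For small constants $s\in\mathbb{C}$ we have $\cN(s)=\dv\mathcal{U}(s)+\mathcal{V}(s)$. Here $\mathcal{U}$ and $\mathcal{V}$ are holomorphic in $(s,t)$ in a fixed neighborhood of zero and bounded independently of $\eps$, and $\rho^2\mathcal{U}$ is regular.
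\end{lem}
\begin{proof}
The function $\rho^4\cN(s)$ is regular, so $\cN(s)$ is bounded on the caps. By using a cut-off function, it suffices to find the decomposition on $|\nu|\le\frac14$. There
\[
R=r_0+w_0+p\,w_1+s .
\]
We regard all quantities as functions of the independent variables $(\nu,\eps,\psi)$. They are $\pi$-periodic in $\psi$ and even in $\eps$. On such functions,
\[
\frac{d}{d\theta}=\cD:=\frac1{z_0'}\,\partial_\nu,\qquad \frac{d}{d\psi}=\partial_\psi+\cD .
\]
Let $\cO_n$ be the class of smooth functions of these variables, holomorphic in $(s,t)$, which vanish to order $n$ at $\nu=\eps=0$. They are $O(\rho^n)$. Since $1/z_0'\in\cO_2$, we have $\cD\cO_n\subset\cO_{n+1}$.

Now $e^{-R}\in\cO_2$ and $p\in\cO_1$. Hence $y$, $Q$ and the last term of \eqref{EL} belong to $\cO_3$, and
\[
\mathcal{H}\equiv\phi-P\phi_P-(\partial_\psi+\cD)\phi_P-k\pmod{\cO_3}.
\]
Here $P=w_0'+U$, with $U=p(1+w_1')+w_1\cD p\in\cO_1$. Put
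\[
W=\phi_P(\psi,w_0'+U)-\phi_P(\psi,w_0').
\]
The derivative of $\phi-P\phi_P$ with respect to $P$ is $-P\phi_{PP}$. Its increment between $w_0'$ and $w_0'+U$ is therefore $-w_0'W-\frac12\phi_{PP}U^2$ modulo $\cO_3$. Using \eqref{cell}, we get
\[
e^{w_0}\mathcal{H}\equiv e^{w_0}(k_0-k)-\tfrac12aU^2-(\partial_\psi+\cD)(e^{w_0}W)\pmod{\cO_3}.
\]
By the choice of $w_1$, we have $e^{w_0}W\equiv\bar a\,p$ modulo $\cO_2$, and $\bar a\,p$ does not depend on $\psi$. Also $k-k_0\in\cO_2$. It follows that $\mathcal{H}\in\cO_2$ and
\begin{equation}\label{mean}
\langle e^{w_0}\mathcal{H}\rangle\equiv\langle e^{w_0}\rangle(k_0-k)-\bar a\big(\tfrac12p^2+\cD p\big)\pmod{\cO_3}.
\end{equation}
To leading order $p=-c\nu$, $\cD=\frac c2\rho^2\partial_\nu$ and $h-1=\frac12B\eps^2$. Thus
\[
\tfrac12p^2+\cD p\equiv-\tfrac12c^2\eps^2\equiv-\frac{c^2}{B}(h-1)\pmod{\cO_3},
\]
and the definition of $\lambda$ shows that \eqref{mean} belongs to $\cO_3$.

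We have $\cN(s)=\rho^{-4}K$, where
\[
K=\tfrac c2\,(\rho^2z_0')(\rho^2e^{r_0})\,e^{s+pw_1}\,e^{w_0}\mathcal{H}.
\]
By the above, $K\in\cO_2$ and $\langle K\rangle\in\cO_3$. By $\Gamma$-invariance, $K$ is unchanged under $(\nu,\psi)\mapsto(-\nu,-\psi)$. So $\langle K\rangle$ is even in $\nu$ as well as in $\eps$, and it has no terms of order three. Hence $\langle K\rangle\in\cO_4$, and $\rho^{-4}\langle K\rangle$ is bounded.

It remains to treat the part of mean zero. Along the meridians of $\Sp$ we have $d\psi/d\nu=z_0'+\alpha'=\gamma/\rho^2$, with $\gamma(\nu,\eps)$ smooth and positive. Suppose that $K_1\in\cO_n$ has mean zero, and let $K_2\in\cO_n$ be its primitive in $\psi$ of mean zero. Then
\[
\frac{K_1}{\rho^4}=\dv\Big(\frac{K_2}{\gamma\rho^2}\,\frac{\partial}{\partial\nu}\Big|_\chi\Big)-\frac{K_3}{\rho^4},\qquad
K_3=\rho^4\,\partial_\nu\Big(\frac{K_2}{\gamma\rho^2}\Big),
\]
where the last derivative is taken at fixed $\psi$. The function $K_3$ belongs to $\cO_{n+1}$ and has mean zero. Applying this twice, starting from $K-\langle K\rangle\in\cO_2$, gives the decomposition.
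\end{proof}

\section{A Uniform Existence Theorem}
Let $D_x\subset\Sp$ be the disc of center $x$ and radius $\rho(x)^2/8$. Since $|\nabla\rho|\le1$ and $\rho\le\sqrt2$, the function $\rho$ is comparable to $\rho(x)$ on the concentric disc of twice this radius. For complex valued functions and vector fields we set
\[
|f|_\eps=\sup_\Sp|f|+\sup_{x\in\Sp}\rho(x)\,[f]_{1/2,D_x},\qquad
\|v\|=\|v\|_{W^{1,8}(\Sp)}+|\rho^2\nabla v|_\eps ,
\]
where $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. The norm $|\cdot|_\eps$ is submultiplicative, regular functions are bounded in it independently of $\eps$, and $|v|_\eps\le C\|v\|$. Let $\mathcal{X}$ be the complex Banach space of $\Gamma$-invariant functions with $\|v\|<\infty$. In this section all constants are independent of $\eps$.
\begin{lem}\label{linear}
Suppose that the distribution $\dv Y+f$ is $\Gamma$-invariant. Then the invariant solution of $(\Delta+2)w=\dv Y+f$ satisfies
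\[
\|w\|\le C\big(\|Y\|_{L^8}+|\rho^2Y|_\eps+\|f\|_{L^4}\big).
\]
\end{lem}
\begin{proof}
By Remark \ref{kernel} and $L^p$ theory on the round sphere, the right hand side bounds $\|w\|_{W^{1,8}}$, and hence $\sup|w|$. Fix $x$, put $d=\rho(x)^2$, and dilate the doubled disc around $x$ by the factor $1/d$. The equation becomes
\[
\Delta w=\dv(dY)+d^2(f-2w)
\]
on a disc of fixed size with uniformly smooth metric. There $dY$ is bounded in $C^{1/2}$ by $C|\rho^2Y|_\eps$, and the $L^4$ norm of $d^2f$ is at most $d^{3/2}\|f\|_{L^4(\Sp)}$. The interior Schauder and $W^{2,4}$ estimates (see \cite{GT}) bound $w$ in $C^{1,1/2}$ on the dilate of $D_x$. This is the required bound on $|\rho^2\nabla w|_\eps$.
\end{proof}
\begin{lem}\label{nonlinear}
There is $\delta_1>0$ such that for $\|v\|<\delta_1$ and $|t|<\delta_1$ we have $\cN(v)=\dv Y+f$, where
\[
\|Y\|_{L^8}+|\rho^2Y|_\eps+\|f\|_{L^4}\le C,
\]
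and $Y$, $f$ depend holomorphically on $(v,t)$ in these norms.
\end{lem}
\begin{proof}
By Lemma \ref{lagr} and the regularity of $u^*$, the density of our functional is $\rho^{-4}\mathcal{G}(v,\rho^2\nabla v,t)$ with $\mathcal{G}$ regular. Taylor's formula in the second argument puts it in the form
\[
\rho^{-4}\mathcal{G}_0(v)+\rho^{-2}\mathcal{G}_1(v)\cdot\nabla v+\mathcal{G}_2(v,\rho^2\nabla v)(\nabla v,\nabla v),
\]
with regular coefficients. In the Euler--Lagrange expression of the first two terms, the contributions containing $\nabla v$ cancel. What is left at a point $x$ is the value at $x$ of $\cN(s)$, for the constant $s=v(x)$. Therefore
\[
\cN(v)=\cN(s)\big|_{s=v}-\dv(\mathcal{A}\nabla v)+\mathcal{B}(\nabla v,\nabla v),
\]
where $\mathcal{A}$ and $\mathcal{B}$ are regular functions of $(v,\rho^2\nabla v,t)$. By Lemma \ref{error} and the chain rule, we may take
\[
Y=\mathcal{U}(v)-\mathcal{A}\nabla v,\qquad
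f=\mathcal{V}(v)-\partial_s\mathcal{U}(v)\cdot\nabla v+\mathcal{B}(\nabla v,\nabla v).
\]
All the coefficients are bounded, and $\nabla v$ is bounded in $L^8$. This gives the bounds in $L^8$ and $L^4$. The field $\rho^2Y$ is a regular function of $(v,\rho^2\nabla v,t)$, which gives the remaining bound. Holomorphy follows by expanding the coefficients in power series.
\end{proof}
\begin{thm}\label{exist}
There is $t_2>0$ such that for each $\eps\in(0,1]$ there is a holomorphic map $t\mapsto v_t\in\mathcal{X}$, defined for $|t|<t_2$, with $\cN(v_t)=0$ and $\|v_t\|\le C|t|$. For real $t$, the surface $\Sigma[u^*+v_t]$ is a smooth embedded sphere of constant mean curvature $k/2$ for $g_{c,t}$. Its volume $\widehat V(\eps,t)$ extends holomorphically to $|t|<t_2$, and
\begin{equation}\label{volbound}
|\widehat V(\eps,t)|\le C\eps^{-3}.
\end{equation}
\end{thm}
\begin{proof}
Define
\[
\mathcal{T}(v,t)=v+j^{-1}(\Delta+2)^{-1}\big(j^{-1}\cN(v)\big).
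\]
The function $j^{-1}$ is invariant and uniformly smooth, so multiplication by it preserves the estimates above. By the last two lemmas, $\mathcal{T}$ is a holomorphic map into $\mathcal{X}$, bounded by a constant on $\{\|v\|<\delta_1,\ |t|<\delta_1\}$.

For $t=0$ we have $\cN(0)=0$. By \eqref{jacobi}, the derivative of $\cN$ at this point is $v\mapsto-j(\Delta+2)(jv)$. Thus $\mathcal{T}(0,0)=0$ and $D_v\mathcal{T}(0,0)=0$. On a smaller fixed neighborhood, Cauchy's estimates give
\[
\|\mathcal{T}(0,t)\|\le C|t|,\qquad \|D_v\mathcal{T}(v,t)\|\le C(\|v\|+|t|).
\]
Hence, for $|t|$ less than some $t_2$ independent of $\eps$, the map $\mathcal{T}(\cdot,t)$ is a contraction of a ball of fixed radius. Its fixed point $v_t$ is holomorphic in $t$, is real for real $t$, and satisfies $\|v_t\|\le C|t|$.

For real $t$ we obtain a $C^{1,1/2}$ weak solution of the constant mean curvature equation, which is smooth by elliptic regularity. It is embedded if $t_2$ is small. Finally, Lemma \ref{lagr} gives the holomorphic extension of the volume and the bound $|\widehat V|\le C\int\rho^{-4}d\mu\le C\eps^{-3}$.
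\end{proof}

\section{The Energy Function}
In this section we fix $h$ and let $t$ tend to zero, so no uniformity is needed. By Remark \ref{kernel} and the usual implicit function theorem, for $(k,t)$ near $(h,0)$ there is a $\Gamma$-invariant sphere of mean curvature $k/2$ for $g_{c,t}$, which depends smoothly on $(k,t)$. We call the value of $\Area_t-k\Vol$ on this sphere its \emph{energy}, and denote it by $\mathcal{E}(k,t)$. Since the sphere is a critical point, its volume is $-\partial_k\mathcal{E}$.

We say that a function of $\eps>0$ is \emph{meromorphic} if it extends meromorphically to a neighborhood of $\eps=0$. By partial fractions and the identity $\arctan(1/\eps)=\frac\pi2-\arctan\eps$, the integrals $\int_{-1}^1\nu^n\rho^{-4}d\nu$ and the volume $V_0$ are meromorphic.
\begin{prop}\label{energy}
We have $\mathcal{E}(h,t)=\mathcal{E}(h,0)+t^2\mathcal{E}_2(h)+O(t^3)$, with
\[
\mathcal{E}_2=M(\eps)-A(\eps)\cos\varphi(\eps).
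\]
Here $M$ is meromorphic, the functions $A$ and $\varphi-4\pi/(c\eps)$ are analytic at $\eps=0$, and $A(0)=3\pi c^4/(64B)$.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $m=N_1^2-N_2^2=\re q^2$. The integrand of \eqref{area} is
\[
1+tm+t^2\big(|q|^2-\tfrac12m^2\big)+O(t^3).
\]
On the rotational sphere $\int m\,dA=0$, so the energy has no term of order $t$. Write the first variation of $\int m\,dA$, for an outward normal speed $u$, as $\int\sigma u\,dA$. Differentiating the Euler--Lagrange equation in $t$ shows that the normal speed $u_1$ of our family satisfies $Lu_1=\sigma$. Consequently
\begin{equation}\label{E2}
\mathcal{E}_2=\int\Big(1-\nu^2-\tfrac14(1-\nu^2)^2\Big)dA+\frac12\int\sigma u_1\,dA .
\end{equation}
The first integral is meromorphic by \eqref{jacobi}.

\textbf{Step 2.} We compute $\sigma$. The gradient of $(N_1^2-N_2^2)/|N|$ at a unit vector $N$ is $2(N_1E_1-N_2E_2)-mN$. The function $\sigma$ is the ambient divergence of this field, where, for $\nu\ne0$, we extend $N$ by vertical translations. As the $E_i$ are divergence free and $N$ has divergence $h$,
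\[
\sigma=\re\big(2(E_1+iE_2)q-2q\,N(q)-hq^2\big).
\]
The extension is $q=e^{-i\psi}T(h-ic\nu)$, with $T$ and $\nu$ functions of $r$. We use \eqref{normal}, \eqref{profile} and the relations $T_r=\frac12(1-T^2)$ and $Te_\theta(\psi)=-\frac12(1+T^2)$. They give
\begin{align*}
\frac{(E_1+iE_2)q}{q^2}&=\frac{h+ic\nu}{F}\left(-1+\frac{ic\rho^2(h+ic\nu)}{2(1+\eps^2)\nu}\right),\\
\frac{N(q)}{q}&=\frac{h+ic\nu}{F}\left(\frac{B\rho^2}{2}+\frac{ich\rho^2(1-\nu^2)}{2(1+\eps^2)\nu}\right)-\frac{iB\nu}{c}.
\end{align*}
Twice the difference of the two large brackets is $-\big(2F+h\rho^2(h-ic\nu)\big)/(1+\eps^2)$. Hence
\[
\sigma=-\frac{h}{1+\eps^2}\re\Big(\big(3+2\eps^2+\nu^2-\tfrac i2\beta\nu\big)q^2\Big).
\]
After conjugation, this reads
\[
\sigma\,dA=-\frac{4h}{B}(1-\nu^2)\re\big(Ge^{2i(\Theta-\chi)}\big)d\mu,\qquad
G=\frac{3+2\eps^2+\nu^2+\frac i2\beta\nu}{\rho^4}.
\]

\textbf{Step 3.} We solve $Lu_1=\sigma$. For any function $f(\nu)$,
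\[
(\Delta+2)\Big(\frac{f\,e^{-2i\chi}}{1-\nu^2}\Big)=(1-\nu^2)\Big(\frac{f'}{1-\nu^2}\Big)'e^{-2i\chi}.
\]
Let $f$ be the solution of
\begin{equation}\label{ode}
\Big(\frac{f'}{1-\nu^2}\Big)'=Ge^{2i\Theta},\qquad f(\pm1)=0 .
\end{equation}
It is divisible by $(1-\nu^2)^2$, so the function $-\frac{4h}B\re\big(fe^{-2i\chi}\big)/(1-\nu^2)$ is smooth on $\Sp$. It differs from $u_1$ by an element of the kernel of $L$, which does not contribute to \eqref{E2}. Integrating by parts,
\begin{equation}\label{quad}
\frac12\int\sigma u_1\,dA=-\frac{8\pi h^2}{B^2}\int_{-1}^1\frac{|f'|^2}{1-\nu^2}\,d\nu .
\end{equation}
Equation \eqref{ode} can be integrated in closed form. Put
\begin{gather*}
\eta=\frac{4+4\eps^2-\beta^2}{2i\beta},\qquad
\Pi=3\eta+\frac{3i\beta+(4+i\beta\eta)\nu}{\rho^2},\\
Z=3+\eps^2-i\beta\nu-2\nu^2+\eta(3\nu-\nu^3).
\end{gather*}
Since $2\Theta'=\beta/\rho^2$, differentiation gives
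\[
\big(\Pi e^{2i\Theta}\big)'=(4\eps^2-\beta^2)\,Ge^{2i\Theta},\qquad
\big(Ze^{2i\Theta}\big)'=(1-\nu^2)\,\Pi e^{2i\Theta}.
\]
Note that $\beta^2>16\eps^2$. With $J=\big[Ze^{2i\Theta}\big]_{-1}^1$, we conclude that
\[
(4\eps^2-\beta^2)f'=(1-\nu^2)\big(\Pi e^{2i\Theta}-\tfrac34J\big).
\]
Therefore \eqref{quad} equals
\[
\frac{8\pi h^2}{B^2(\beta^2-4\eps^2)^2}\left(\frac34|J|^2-\int_{-1}^1(1-\nu^2)|\Pi|^2\,d\nu\right).
\]
The last integral is meromorphic. Finally $Z(\pm1)=(1+\eps^2)(1\mp ic/h)$, so that
\[
|J|^2=2|Z(1)|^2(1-\cos\varphi),\qquad
\varphi=\frac{2\beta}{\eps}\Big(\frac\pi2-\arctan\eps\Big)-2\arctan\frac ch .
\]
This proves the formula for $\mathcal{E}_2$, with
\[
A=\frac{12\pi h^2|Z(1)|^2}{B^2(\beta^2-4\eps^2)^2}.
\]
At $\eps=0$ we have $h=1$, $\beta=4/c$ and $|Z(1)|^2=B$, which gives the assertions on $A$ and $\varphi$.
\end{proof}

\section{Unstable Spheres and Isoperimetric Domains}
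We now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{asym}]
By \eqref{volbound} and Cauchy's estimates, for $|t|\le t_2/2$ we have
\begin{equation}\label{taylor}
\widehat V(\eps,t)=V_0+tV_1+t^2V_2+O\big(|t|^3\eps^{-3}\big),\qquad |V_2|\le C\eps^{-3},
\end{equation}
uniformly in $\eps$. We identify the coefficients for each fixed $\eps$. By the uniqueness in Theorem \ref{mmpr}, we have $\widehat V(\eps,t)=-\partial_k\mathcal{E}(k,t)$ for small real $t$, with $k$ given by \eqref{ansatz}. Since $k_0$ and $\lambda$ are even, $k=h+t^2k_2+O(t^4)$, where $k_2$ is an affine function of $h$. Hence $V_1=0$ and
\[
V_2=k_2\frac{dV_0}{dh}-\frac{d\mathcal{E}_2}{dh},\qquad\text{where }\ \frac{d}{dh}=\frac{h}{B\eps}\frac{d}{d\eps}.
\]
Proposition \ref{energy} now gives
\[
\frac{B\eps^3}{4\pi^2}V_2=M_1(\eps)+\frac{A(0)}{\pi c}\sin\Big(\frac{4\pi}{c\eps}+\varphi_0\Big)+O(\eps),
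\]
with $M_1$ meromorphic and $\varphi_0$ constant. The left hand side is bounded by \eqref{taylor}. So $M_1$ has no pole, and $M_1=b+O(\eps)$ for a constant $b$. As $A(0)/(\pi c)=3c^3/(64B)$, it follows from \eqref{V0} and \eqref{taylor} that $\widehat V(\eps,t)$ equals the right hand side of \eqref{formula}.

It remains to show that $k_0(t)=2H_X$. For small $t$, the spheres of Theorem \ref{exist} have mean curvatures decreasing to $k_0(t)/2$ and volumes tending to infinity as $\eps\to0$. By Theorem \ref{mmpr}, the first fact gives $k_0(t)\ge2H_X$, and the second excludes strict inequality.
\end{proof}

For the last part of Theorem \ref{main} we recall some standard facts on the isoperimetric problem in a homogeneous manifold diffeomorphic to $\R^3$; see \cite{MMPR1}, and \cite{Na} for small volumes.
\begin{enumerate}
\item[(a)] Isoperimetric domains exist for every volume. They are compact, and their boundaries are smooth connected cmc surfaces. For small volumes these surfaces are spheres.
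\item[(b)] The isoperimetric profile $I$ is locally Lipschitz and has one-sided derivatives. The mean curvature $H$ of a solution of volume $v$ satisfies $I'_+(v)\le2H\le I'_-(v)$.
\end{enumerate}
\begin{lem}\label{compact}
Let $\Omega_n$ be isoperimetric domains whose volumes converge to $v\in(0,\infty)$. After left translations, a subsequence converges smoothly to an isoperimetric domain of volume $v$.
\end{lem}
\begin{proof}
By (a) and (b), the boundaries are connected and have bounded area and mean curvature. The monotonicity formula then bounds their diameters. After translations, a subsequence converges in $L^1$ to a set $\Omega$ of volume $v$ and perimeter at most $I(v)$. So $\Omega$ is an isoperimetric domain, and the perimeters converge to that of $\Omega$. Thus $\partial\Omega_n$ converges to $\partial\Omega$ with multiplicity one, and the convergence is smooth by Allard's theorem.
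\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_0=3c^3t^2/(64B)>0$ and $x=1/\eps$, so that $H$ decreases to $H_X$ as $x\to\infty$. If $t_0$ is small, then $|\mathcal{R}|\le m_0/4$ in \eqref{formula} for all large $x$. Given a large volume $v$, define $x_*$ by $v=4\pi^2B^{-1}x_*^3(1+bt^2)$. On the interval $|x-x_*|\le m_0x_*/20$, and for $t_0$ small, formula \eqref{formula} gives
\[
\left|\frac{B\,(V(H)-v)}{4\pi^2x_*^3}-m_0\sin\Big(\frac{4\pi x}{c}+\varphi_0\Big)\right|\le\frac{m_0}{2}.
\]
The sine has period $c/2$, and the length of the interval is proportional to $v^{1/3}$. So, for some $\delta>0$, the function $V-v$ changes sign at least $\delta v^{1/3}$ times in each direction.

\textbf{Proof of (i) and (ii).} It follows that $V'(H)>0$ for values of $H$ arbitrarily close to $H_X$. By Lemma \ref{koiso} and Theorem \ref{asym}, this proves (i). Next consider a value of $H$ at which $V-v$ passes from positive to negative. Since $V$ is analytic, $V'<0$ on a punctured neighborhood of $H$. Thus $S_H$ is a smooth limit of stable spheres, and so it is stable. Spheres with different mean curvatures are not congruent, and (ii) follows.

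\textbf{Proof of (iii).} We claim that there is no continuous function $v\mapsto H(v)$, defined for all large $v$, such that $V(H(v))=v$. Such a function would be injective, hence monotone. It would tend to $H_X$ as $v\to\infty$, because $V$ is bounded away from $H_X$. Then $V$ would be monotone near $H_X$, which is not the case.

The leaves of a smooth product foliation of the complement of a point bound nested domains which exhaust $X$. If the leaves were cmc spheres, their mean curvature, as a function of the enclosed volume, would contradict the claim.

\textbf{Proof of (iv).} Suppose that for each $v>0$ the isoperimetric domain $\Omega_v$ is unique up to congruence. By Lemma \ref{compact}, the genus and the mean curvature $H(v)$ of $\partial\Omega_v$ are continuous functions of $v$. By (a), the genus is then always zero. Theorem \ref{mmpr} shows that $\partial\Omega_v$ is congruent to $S_{H(v)}$, so $V(H(v))=v$. This contradicts the claim above and completes the proof.
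\end{proof}

\begin{rem}
We do not decide whether the isoperimetric domains of these metrics are always balls, and we do not treat large values of $t$. If for $0<|t|<t_0$ the isoperimetric domains of large volume are balls, the last argument shows that uniqueness fails for an unbounded set of volumes.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AR} U. Abresch and H. Rosenberg. Generalized Hopf differentials. \emph{Mat. Contemp.}, 28:1--28, 2005.
\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou. \emph{Asymptotic Analysis for Periodic Structures}. North-Holland, 1978.
\bibitem{EM} J. M. Espinar and P. Mira. The isoperimetric problem in the Riemannian Heisenberg 3-space. arXiv:2611.08309, 2026.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, second edition, 1983.
\bibitem{HH} W.-T. Hsiang and W.-Y. Hsiang. On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I. \emph{Invent. Math.}, 98:39--58, 1989.
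\bibitem{Ko} M. Koiso. Deformation and stability of surfaces with constant mean curvature. \emph{Tohoku Math. J.}, 54:145--159, 2002.
\bibitem{MMPR1} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros. Isoperimetric domains of large volume in homogeneous three-manifolds. \emph{Adv. Math.}, 264:546--592, 2014.
\bibitem{MMPR2} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros. Constant mean curvature spheres in homogeneous three-manifolds. \emph{Invent. Math.}, 224:147--244, 2021.
\bibitem{MP} W. H. Meeks III and J. P\'erez. Constant mean curvature surfaces in metric Lie groups. In \emph{Geometric Analysis}, Contemp. Math. 570, pages 25--110. Amer. Math. Soc., 2012.
\bibitem{MPT} W. H. Meeks III, J. P\'erez and G. Tinaglia. Constant mean curvature surfaces. arXiv:1605.02512, 2016.
\bibitem{Mi} J. Milnor. Curvatures of left invariant metrics on Lie groups. \emph{Adv. Math.}, 21:293--329, 1976.
\bibitem{Na} S. Nardulli. The isoperimetric profile of a noncompact Riemannian manifold for small volumes. \emph{Calc. Var. Partial Differential Equations}, 49:173--195, 2014.
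\bibitem{To} F. Torralbo. Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds. \emph{Differential Geom. Appl.}, 28:593--607, 2010.
\bibitem{TU} F. Torralbo and F. Urbano. Compact stable constant mean curvature surfaces in homogeneous 3-manifolds. \emph{Indiana Univ. Math. J.}, 61:1129--1156, 2012.
\bibitem{Y} R. Younes. Minimal surfaces in $\psl$. \emph{Illinois J. Math.}, 54:671--712, 2010.
\end{thebibliography}
\end{document}
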